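\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{conj}{Conjecture}[section]
\newtheorem{thm}[conj]{Theorem}
\newtheorem{lem}[conj]{Lemma}
\newtheorem{rem}[conj]{Remark}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{\Large On the conjecture of Loh and Sudakov}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In 2007 Po-Shen Loh and Benny Sudakov conjectured that a graph of maximum
degree $\Delta$, whose vertices are divided into blocks of equal size
$(1+o(1))\Delta$, decomposes into independent transversals whenever each vertex
has only $o(\Delta)$ neighbours in each block. An approximate decomposition was
later found by Chakraborti and Tran.

We prove the conjecture, in a stronger form which allows $o(\Delta)$
exceptional vertices for each block. It follows that the strong chromatic number
of a $K_{t,t}$-free graph is $(1+o(1))\Delta$, and that the list and
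correspondence packing numbers of every graph are at most $(1+o(1))\Delta$. The
proof combines the semi-random method with switchings along short alternating
paths.
\end{abstract}

\section{Introduction}

Let $G$ be a finite graph whose vertex set is partitioned into non-empty
{\em blocks}. An {\em independent transversal} is an independent set with
exactly one vertex in each block. The basic condition for its existence is due
to Haxell \cite{h1}.

\begin{thm}
\label{H}
If $G$ has maximum degree at most $\Delta$ and every block has at least
$2\Delta$ vertices, then $G$ has an independent transversal.
\end{thm}

The factor $2$ is best possible in general. Define the {\em local degree} as
the largest number of neighbours that a vertex has in a single block other than
its own. Extending a theorem of Reed and Sudakov \cite{rs} on list colouring,
Loh and Sudakov \cite{ls} showed that the factor $2$ disappears when the local
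degree is small. (For versions with average degrees see \cite{gs} and
\cite{kk}.)

\begin{thm}
\label{LS}
For every $\eps>0$ there is $\gamma>0$ such that, if $G$ has maximum degree at
most $\Delta$, local degree at most $\gamma\Delta$, and blocks of size at least
$(1+\eps)\Delta$, then $G$ has an independent transversal.
\end{thm}

Suppose now that all blocks have the same size $n$. A {\em strong colouring} is
a proper colouring with $n$ colours in which every block receives every colour,
that is, a partition of $G$ into $n$ independent transversals. Loh and Sudakov
proposed in \cite{ls} (see also \cite{ct}, \cite{z}) that the hypotheses which
give one transversal already give a whole partition.

\begin{conj}
\label{LSc}
For every $0<\eps<1$ there is $\gamma>0$ such that, if $G$ has blocks of size at
least $n$, maximum degree at most $(1-\eps)n$ and local degree at most
$\gamma n$, then $G$ has $n$ disjoint independent transversals.
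\end{conj}

The conjecture connects two colouring problems. The first concerns the
{\em strong chromatic number}, the least $n$ for which every partition into
blocks of size $n$ admits a strong colouring (isolated vertices being added to
make the order divisible by $n$). Alon \cite{a} proved that it is $O(\Delta)$,
and Haxell obtained the bounds $3\Delta-1$ in \cite{h2} and
$(11/4+o(1))\Delta$ in \cite{h3}. The bound $2\Delta$ is conjectured, see
\cite{abz}. The second is the problem of packing list colourings and
correspondence colourings, studied by Cambie, Cames van Batenburg, Davies and
Kang \cite{c1}, \cite{c2}. Here the local degree is $1$, the general bounds of
those papers are about $2\Delta$, and the conjectured ones are $\Delta+O(1)$.

The closest result to Conjecture \ref{LSc} is that of Chakraborti and Tran
\cite{ct}, who found $(1-\eps)n$ disjoint independent transversals under its
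hypotheses.

In this paper we prove Conjecture \ref{LSc} in full. The difficulty in removing
transversals one after another is that the ratio of the degree to the block size
stays about the same, so the remainder is no easier than the original graph. We
build all the colour classes at once and leave each of them slightly incomplete.
Neighbouring blocks then miss different colours, the remaining tasks hardly
interfere with one another, and Theorem \ref{H} is strong enough to finish.

Several ingredients are borrowed. The random procedure is of the kind used in
\cite{rs} and \cite{ls}, with the equalizing coin flips described in \cite{mr}.
Reduction by repeated random splitting comes from \cite{a}, \cite{ls} and
\cite{ct}. Completing a matching by local exchanges is a simple form of
absorption, a method applied in \cite{lsm} to strong colourings of graphs of
linear degree. We use the language of conflict-free matchings from \cite{dp} and
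\cite{gj}, although our conflict graphs may contain large cliques and we do not
use the theorems of those papers.

\section{The result}

After discarding surplus vertices from the blocks, Conjecture \ref{LSc} becomes
the following statement.

\begin{thm}
\label{local}
For every $0<\eps<1$ there is $\gamma>0$ such that every graph with blocks of
size $n$, maximum degree at most $(1-\eps)n$ and local degree at most $\gamma n$
has a strong colouring.
\end{thm}

In fact the local degree need not be small everywhere. Each block may have a few
exceptional neighbours, and these may be adjacent to most of it. So we prove a
more general theorem.

\begin{thm}
\label{main}
For every $0<\eps<1$ there is $\gamma>0$ with the following property. Let $G$ be
a graph with blocks of size $n$ and maximum degree at most $(1-\eps)n$. Suppose
that, for every block $P$, at most $\gamma n$ vertices have more than $\gamma n$
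neighbours in $P$. Then $G$ has a strong colouring.
\end{thm}

The number of blocks is arbitrary. Edges inside a block impose no condition on a
strong colouring, so we always assume that there are none.

We use two probabilistic tools. The first is the Local Lemma (see \cite{mr}): if
each of finitely many events has probability at most $q$ and is mutually
independent of all but at most $D\geq1$ others, and $4qD\leq 1$, then with
positive probability none of them occurs.

The second is a form of Chernoff's inequality. Let $Y=\sum Y_i$, where the $Y_i$
take values in $[0,b]$ and are functions of independent random variables, each
of which affects at most $k$ of the $Y_i$. If $\mathbb EY\leq\mu$ and
$0<t\leq\mu$, then
\begin{equation}
\label{ch}
\mathbb P(|Y-\mathbb EY|\geq t)\leq 2\exp\left(-\frac{t^2}{3kb\mu}\right).
\end{equation}
Indeed, Finner's inequality \cite{f} gives
$\mathbb Ee^{\lambda Y}\leq\prod(\mathbb Ee^{k\lambda Y_i})^{1/k}$, so the usual
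proof applies with the exponent divided by $k$; compare \cite{gl}. Inequality
(\ref{ch}) also holds, with $k=b=1$, for a sum of negatively associated
indicators. We recall from \cite{dr} that the indicators of a uniformly random
subset of prescribed size are negatively associated, and that this property is
preserved by joining independent families and by taking increasing functions of
disjoint subfamilies.

Our first lemma bounds the number of collisions in a random selection.

\begin{lem}
\label{coll}
Let the elements of a finite set $\Omega$ be active independently with
probability $p$. Let $S\subseteq\Omega$ and $\mu\geq p|S|$. For $a\in S$ let
$N(a)\subseteq\Omega\setminus\{a\}$ have at most $D$ elements, and suppose that
every element of $\Omega$ lies in at most $D$ of these sets. Let $Y$ be the
number of active $a\in S$ for which $N(a)$ contains an active element. Then
$$\mathbb P(Y>10\mu pD)\leq 2e^{-\mu/3}+2e^{-\mu pD}.$$
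\end{lem}

\noindent{\bf Proof:}
Let $Z$ count the pairs $(a,b)$ with $a\in S$, $b\in N(a)$ and $b$ active. It is
a sum of independent terms in $[0,D]$ with mean at most $\mu D$. By (\ref{ch}),
$Z\leq2\mu D$ except with probability $2e^{-\mu/3}$.

Order $\Omega$ linearly. Let $Z^+\leq Z$ be the number of $a\in S$ for which
$N(a)$ contains an active element earlier than $a$, and let $Y^+$ be the number
of these $a$ which are active. Reveal the elements in order. Since
$1+(e-1)p\leq e^{2p}$, we obtain $\mathbb E\exp(Y^+-2pZ^+)\leq1$. Hence
$Y^+\leq2pZ+\mu pD$ except with probability $e^{-\mu pD}$. The same holds for
the quantity $Y^-$ defined by the reverse order, and $Y\leq Y^++Y^-$.
\hfill$\square$

\medskip
The next lemma is the heart of the argument. In its application, an edge will be
the assignment of a colour to a vertex.

\begin{lem}
\label{match}
Let $0<\eps<1$ and $K\geq1$, and let $d$ be sufficiently large in terms of
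$\eps$ and $K$. Let $H$ be a finite disjoint union of bipartite graphs, called
pieces, each having two sides of the same size, at most $Kd$. Certain pairs of
edges, always from different pieces, are declared to be in conflict. Suppose
that

\smallskip
{\rm (a)} every degree in $H$ differs from $d$ by at most $d^{0.9}$;

{\rm (b)} every edge is in conflict with at most $(1-\eps)d$ edges, and at most
$K$ of these contain any given vertex;

{\rm (c)} any two vertices on opposite sides of the same piece are joined by at
least $d^2/K$ paths of length three.

\smallskip\noindent
Then $H$ has a perfect matching in which no two edges are in conflict.
\end{lem}

\noindent{\bf Proof:}
Put
$$\delta_0=\frac{\eps^3}{10^6K^3},\qquad \beta=\frac{2000K\delta_0^2}{\eps}.$$
Choose $0<\delta<\delta_0$ so small that, with
$R=\lceil\delta^{-1}\log\delta^{-1}\rceil$,
\begin{equation}
\label{beta}
1000K\eps^{-1}(\delta_0^2+R\delta^2)+3K\delta\leq\beta .
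\end{equation}
Let $\delta_1=\cdots=\delta_R=\delta$, let $s_0=\rho_0=1$, and define
$$s_{i+1}=e^{-\delta_i}s_i,\qquad \rho_{i+1}=\rho_i-(1-\eps/2)\delta_is_i .$$
Then $s_{R+1}\leq\delta$. Moreover
$\sum\delta_is_i\leq\delta_0+\delta/(1-e^{-\delta})\leq1+\eps/4$, so that
$\rho_i\geq\eps/4$ for all $i$. None of these constants depends on $d$. Below,
$o(1)$ refers to $d\to\infty$ and is uniform in $H$.

We construct a conflict-free matching $M$ in rounds $i=0,1,\ldots,R$. At the
start $M$ is empty, all vertices are {\em open} and all edges are {\em live}. In
round $i$ write $s=s_i$, $\rho=\rho_i$ and $\kappa=\rho_{i+1}/\rho_i$, and make
each live edge {\em active} independently with probability
$$p=\frac{\delta_i}{s\rho d}.$$
An active edge is {\em spoiled} if it meets, or is in conflict with, another
edge active in the same round. The active edges which are not spoiled are added
to $M$. The ends of all active edges, spoiled or not, cease to be open.

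A live edge $e$ remains live if both its ends remain open, no edge in conflict
with $e$ is active, and an independent coin attached to $e$ shows heads. The
coin is biased so that the last two conditions hold together with probability
exactly $\kappa$. We check below that this is possible.

These rules keep $M$ a conflict-free matching. Let $M_0$ be the part of $M$
chosen in round $0$. Call an edge of $H$ {\em unblocked} if no edge in conflict
with it has been active so far. For vertices $x,y$ on opposite sides of a piece,
a {\em bridge} is an edge $x'y'\in M_0$ such that $xy'x'y$ is a path and both
$xy'$ and $x'y$ are unblocked. Finally, a {\em test set} is either the vertex
set of a piece or, for an edge $e$, the set of ends of the edges in conflict
with $e$. Every test set has at most $2Kd$ elements.

We claim that the rounds can be carried out so that, for
$0\leq i\leq R+1$, the following hold after the first $i$ rounds.

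\begin{enumerate}
\item[(i)] Every open vertex lies in $(1+o(1))s_i\rho_id$ live edges.
\item[(ii)] Every edge of $H$ is in conflict with at most
$(1-\eps+o(1))s_i^2d$ edges having both ends open.
\item[(iii)] Every test set contains at most $(2K+o(1))s_id$ open vertices.
\item[(iv)] Every test set contains at most
$1000K\eps^{-1}d\sum_{j<i}\delta_j^2$ vertices which are neither open nor
covered by $M$.
\item[(v)] If $i\geq1$, any two vertices on opposite sides of a piece have at
least $(1-o(1))\rho_i^2\delta_0d/(2K)$ bridges.
\end{enumerate}

This is clear for $i=0$. Fix an outcome of the first $i$ rounds satisfying
(i)--(v), and consider the next round. By (ii), for every edge $e$ of $H$ the
probability that no edge in conflict with $e$ is active is at least
\begin{equation}
\label{kappa}
1-p(1-\eps+o(1))s^2d\geq1-(1-\eps/2)\delta_is/\rho=\kappa .
\end{equation}
So the required coins exist. We now check each instance of each condition.
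Unless stated otherwise, we use (\ref{ch}) with $\mu=O(d)$ and $t=d^{0.9}$.

For (i), fix an open vertex $x$. Count the live edges $xy$ such that no other
edge at $y$ is active, no edge in conflict with $xy$ is active, and the coin of
$xy$ shows heads. If $x$ remains open, this count is its new live degree.
Conflicts involve different pieces, so the first requirement is independent of
the other two, and each term has mean $(e^{-\delta_i}+o(1))\kappa$. An edge of
the piece of $x$ affects at most one term, and any other edge affects at most
$K$ terms by (b). Hence the count is concentrated around
$(1+o(1))s_{i+1}\rho_{i+1}d$.

For (ii), an edge with both ends open keeps this property with probability
$e^{-2\delta_i}+o(1)$, by (i). Among the edges in conflict with a given edge, at
most $2K$ are affected by one activation, by (b). For (iii), an open vertex
remains open with probability $e^{-\delta_i}+o(1)$, and one activation affects
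at most two vertices. In both cases (\ref{ch}) gives the required bound.

For (iv), let $S$ be the set of live edges meeting a given test set. By (i) and
(iii), $p|S|\leq\mu:=3K\delta_isd$. Let $N(a)$ consist of the other live edges
which meet $a$ or are in conflict with $a$. Lemma \ref{coll} applies with
$D=4d$. It bounds the number of spoiled edges of $S$ by
$$10\mu pD=120K\delta_i^2d/\rho\leq480K\eps^{-1}\delta_i^2d .$$
A vertex which ceases to be open without being covered lies in a spoiled edge,
and each edge has two ends. This gives (iv).

For (v) in round $0$, fix $x,y$ and let $S$ consist of the middle edges of
$\lceil d^2/K\rceil$ paths $xy'x'y$. By (\ref{ch}), at least $3\delta_0d/(4K)$
of them are active. For $a=x'y'\in S$ let $N(a)$ consist of the other edges
which meet $a$ or are in conflict with one of $a$, $xy'$, $x'y$. Then
$|N(a)|\leq6d$. A given edge meets at most $3d$ members of $S$ and is in
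conflict with at most $d$ of them. It is also in conflict with at most $2K$
edges at $x$ or $y$, each of which belongs to at most $2d$ of the paths. Thus
Lemma \ref{coll} applies with $D=8Kd$ and $\mu=2\delta_0d/K$. It shows that all
but $160\delta_0^2d\leq\delta_0d/(4K)$ of the active edges of $S$ are bridges,
which gives (v).

In a later round, a bridge remains a bridge provided that no edge in the union
of two prescribed sets is active. By (\ref{kappa}) this has probability at least
$\kappa^2$. Since $M_0$ is a matching, distinct bridges give distinct edges at
$x$ and distinct edges at $y$. So one activation affects at most $2K$ bridges,
and (\ref{ch}) gives (v) again.

Each of the above estimates fails with probability at most
$\exp(-\Omega(d^{0.8}))$. Call two pieces adjacent if they contain edges in
conflict. A piece is adjacent to $O(d^3)$ others. Each estimate belongs to a
piece and depends only on the random choices in pieces at distance at most two
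from it, and $O(d^2)$ estimates belong to each piece. By the Local Lemma, some
outcome of the round satisfies all of them. The claim follows.

\medskip
It remains to complete $M$. By (iii), (iv) and (\ref{beta}), every test set now
contains at most $\beta d$ uncovered vertices. The two sides of a piece contain
equally many uncovered vertices. Pair them off arbitrarily, and call each pair
$(x,y)$ a {\em demand}. An {\em option} is a demand $(x,y)$ together with one of
its bridges $x'y'$, and its {\em new edges} are $xy'$ and $x'y$. By (v), every
demand has at least $\eps^2\delta_0d/(64K)$ options.

Form a graph on the options, whose blocks are the demands. Join two options of
different demands if they use the same bridge, or if a new edge of one is in
conflict with a new edge of the other. We estimate the degree of an option.

Its bridge is used by at most $\beta d$ other options, since its piece contains
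at most $\beta d$ demands. Next let $e$ be one of its two new edges. Every new
edge has an uncovered end. By (b) and the bound for the test set of $e$, at most
$K\beta d$ edges in conflict with $e$ have an uncovered end. Each of them is a
new edge of at most one option, because its uncovered end determines the demand
and its other end determines the bridge. So the degree is at most $3K\beta d$.

Our choice of $\delta_0$ gives $\eps^2\delta_0/(64K)\geq6K\beta$. By Theorem
\ref{H} we can choose one option for each demand, no two of them adjacent.
Replace each chosen bridge by the two new edges of its option. The bridges are
distinct, so the result is a perfect matching. The new edges are unblocked, so
they are not in conflict with $M$, and by our choice they are not in conflict
with one another. \hfill$\square$

\medskip
We can now treat the case in which the local degrees and the number of
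exceptions are bounded. The exceptional vertices are dealt with in advance, by
restricting the colours available to each part of a block.

\begin{lem}
\label{bounded}
Let $0<\eps<1$ and let $n$ be sufficiently large. Let $G$ have blocks of size
$n$ and maximum degree at most $(1-\eps)n$. Suppose that for every block $P$ the
set $Z(P)$ of vertices with more than $50$ neighbours in $P$ has at most $50$
elements. Then $G$ has a strong colouring.
\end{lem}

\noindent{\bf Proof:}
Put $m=\lfloor n^{1/10}\rfloor$, $\theta=\eps/2$ and $d=\theta m$. Divide each
block $P$ into at most $2^{50}$ classes according to the neighbourhoods in
$Z(P)$. Partition each class with at least $m^2$ elements into sets of size $m$
or $m+1$. The other classes contain at most $2^{50}m^2$ vertices in all, which
we call {\em strays}. As $n$ is large, we can add the strays to distinct sets
among those just formed. The resulting sets, of size between $m$ and $m+2$, are
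the {\em cells} of $P$.

A vertex $v$ {\em dominates} a cell $B\subseteq P$ if $v\in Z(P)$ and $v$ is
adjacent to all vertices of $B$ other than a possible stray. If $v$ does not
dominate $B$, then it has at most $50$ neighbours in $B$. Let $a_P(v)n$ be the
total size of the cells of $P$ dominated by $v$. Then
$$\sum_Pa_P(v)\leq(1+2/m)(1-\eps)\leq1-\theta,\qquad\mbox{so}\qquad
\pi_v:=\prod_P(1-a_P(v))\geq\theta .$$

Independently in each block, distribute the $n$ colours among the cells
uniformly at random, so that the cell $B$ receives a list $C(B)$ of $|B|$
colours. A colour $c$ is {\em free} for $v$ if it lies in the list of no cell
dominated by $v$. This has probability $\pi_v$. Call the pair $(v,c)$
{\em good} if $c$ is free for $v$ and an independent coin, with probability
$\theta/\pi_v$ of heads, shows heads. Thus $(v,c)$ is good with probability
$\theta$, independently of the lists in the block of $v$.

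For each cell $B$ form a piece whose sides are $B$ and a copy of $C(B)$, and
whose edges are the good pairs. Let $H$ be the disjoint union of the pieces.
Declare two edges $(u,c)$ and $(v,c)$ to be in conflict if $uv$ is an edge of
$G$. A conflict-free perfect matching of $H$ is a strong colouring of $G$. We
show that, for some outcome, Lemma \ref{match} applies with $\eps/2$ in place of
$\eps$ and with $K=\max(50,8/\theta)$.

For (a), fix a cell $B$ and condition on the lists in its block. For $v\in B$,
the indicators that $(v,c)$ is good, $c\in C(B)$, are negatively associated.
Indeed, each other block forbids to $v$ an independent uniformly random set of
colours of prescribed size. For a fixed colour $c$, the lists in a block $P$
affect the goodness of $(v,c)$ only when $v\in Z(P)$, hence for at most $50$
vertices $v$. So (\ref{ch}) applies to the degrees on both sides, and their mean
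is $\theta|B|=d+O(1)$.

For (b), let $(u,c)$ be an edge of $H$ in conflict with $(v,c)$. Then $c$ is
free for $u$, so $u$ does not dominate the cell of $v$. Hence at most $50$ edges
in conflict with $(u,c)$ contain a given vertex of $H$. Now, for arbitrary $u$
and $c$, let $Y_P$ count the neighbours $v\in P$ of $u$ such that $u$ does not
dominate the cell of $v$ and $(v,c)$ is an edge of $H$. Only one cell of $P$
receives $c$, so $Y_P\leq50$. The variable $Y_P$ depends on the coins of the
vertices of $P$, on the lists in $P$, and on the lists in those blocks $Q$ for
which $Z(Q)$ meets $P$. Thus each random choice affects at most $51$ of these
variables. Moreover,
$$\mathbb E\sum_PY_P\leq(1-\eps)n\cdot\frac{m+2}{n}\cdot\theta=(1-\eps+o(1))d .$$
By (\ref{ch}), $\sum Y_P\leq(1-\eps/2)d$ except with probability
$e^{-\Omega(d)}$.

For (c), let $u\in B$, and for $u'\in B\setminus\{u\}$ put
$$w(u')=\sum_{P:\ u'\in Z(P)}a_P(u).$$
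These numbers have sum at most $50$, so $w(u')\leq\theta/2$ for all but
$100/\theta$ vertices $u'$. Fix such a $u'$, and consider separately the blocks
with $u'\notin Z(P)$ and those with $u'\in Z(P)$. We find that a given colour is
free for both $u$ and $u'$ with probability at least
$\pi_u(\pi_{u'}-w(u'))\geq\pi_u\pi_{u'}/2$. It therefore forms good pairs with
both with probability at least $\theta^2/2$. By negative association as before,
$u$ and $u'$ have at least $\theta d/3$ common neighbours in $H$, except with
probability $e^{-\Omega(d)}$. Suppose that these estimates and (a) hold. Then
every $c\in C(B)$ has at least $d/2$ such neighbours $u'$, and each of them lies
on at least $\theta d/4$ paths of length three from $u$ to $c$. This gives
$\theta d^2/8\geq d^2/K$ paths.

Each estimate fails with probability at most $\exp(-\Omega(d^{0.8}))$. Call two
blocks adjacent if an edge of $G$ joins them, so that a block is adjacent to at
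most $n^2$ others. Each block gives rise to $O(n^2)$ estimates, which depend
only on the choices in blocks at distance at most two from it. The Local Lemma
provides an outcome satisfying all of them, and Lemma \ref{match} completes the
proof. \hfill$\square$

\medskip
The last lemma reduces the general case to the bounded one. Call a partitioned
graph an {\em $(n,\alpha,\beta)$-system} if its blocks have size $n$, its
maximum degree is at most $\alpha n$, and for every block $P$ at most $\beta n$
vertices have more than $\beta n$ neighbours in $P$.

\begin{lem}
\label{split}
Let $G$ be an $(n,\alpha,\beta)$-system, where $\alpha,\beta\leq1$ and $n$
exceeds a sufficiently large absolute constant. Then its vertex set has a
partition into sets $V_i$ such that $G[V_i]$, with the blocks $P\cap V_i$, is an
$$(n_i,\ \alpha+n^{-1/40},\ \beta+n^{-1/40})\mbox{-system},\qquad
n^{1/10}\leq n_i\leq2n^{1/10}.$$
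If $\beta\leq n^{-1/5}$, the third parameter can be replaced by $50/n_i$.
\end{lem}

\noindent{\bf Proof:}
Write $n$ as a sum of integers $n_i$ in the stated range. Partition each block,
independently and uniformly at random, into sets $P\cap V_i$ of sizes $n_i$. Let
$Z(P)$ be the set of vertices with more than $\beta n$ neighbours in $P$.

Consider the neighbourhoods $N_G(v)$, the sets $N_G(v)\cap P$ with
$v\notin Z(P)$, and the sets $Z(P)$. Those of the first kind have at most
$\alpha n$ elements, and the others have at most $\beta n$. A vertex lies in at
most $n$ sets of each kind, so a block meets at most $3n^2$ of the sets. For
each such set $S$, negative association and (\ref{ch}) give
$$\mathbb P\left(|S\cap V_i|>\frac{n_i}{n}|S|+n^{-1/40}n_i\right)
\leq2\exp(-n^{1/20}/3).$$
If $|S|\leq n^{4/5}$, we also have
$$\mathbb P(|S\cap V_i|\geq50)\leq(|S|n_i/n)^{50}\leq2^{50}n^{-5}.$$
Take the first event for every $S$ and $i$, except that when
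$\beta\leq n^{-1/5}$ we take the second event for the sets of the last two
kinds. Each event is independent of all but at most $3n^4$ others. By the Local
Lemma, some partition avoids them all. In this partition only the vertices of
$Z(P)\cap V_i$ can exceed the new bound on the number of neighbours in
$P\cap V_i$, and their number is at most the same bound. \hfill$\square$

\medskip\noindent
{\bf Proof of Theorem \ref{main}:}
Let $\gamma$ be sufficiently small in terms of $\eps$, and put
$N=(2\gamma)^{-5}$. If $\gamma n<1$, the hypothesis says that $G$ has no edges.
So we may assume that $n\geq1/\gamma\geq N^{1/10}$.

Starting from the $(n,1-\eps,\gamma)$-system $G$, apply Lemma \ref{split}
repeatedly to every system whose block size exceeds $N$. We arrive at a
partition of $G$ into systems with block sizes $n'\in[N^{1/10},N]$. Along each
sequence of splittings the errors grow faster than geometrically, so their sum
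is at most twice the last one, and hence at most $3(n')^{-1/4}$. The third
parameter of each resulting system is therefore at most
$$\gamma+3(n')^{-1/4}\leq\tfrac12(n')^{-1/5}+3(n')^{-1/4}\leq(n')^{-1/5}.$$

Split each of these systems once more, using the last assertion of Lemma
\ref{split}. We obtain a partition of $G$ into $(n'',1-\eps/2,50/n'')$-systems
with $n''\geq N^{1/100}$. By Lemma \ref{bounded}, applied with $\eps/2$, each of
them has a strong colouring. Their block sizes add up to $n$, so by using
disjoint sets of colours for different systems we obtain a strong colouring of
$G$. \hfill$\square$

\begin{rem}
{\rm Fix $t$, and let $G$ contain no $K_{t,t}$ as a subgraph. Suppose that more
than $\gamma n$ vertices each have more than $\gamma n$ neighbours in a set of
size $n$. For large $n$, counting the $t$-subsets of their neighbourhoods then
produces a $K_{t,t}$. So the last hypothesis of Theorem \ref{main} holds for
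every partition into large blocks, and the strong chromatic number of $G$ is at
most $(1+o(1))\Delta$ as $\Delta\to\infty$. It is always greater than $\Delta$,
since a block of size at most $\Delta$ can be filled with neighbours of one
vertex.}
\end{rem}

\begin{rem}
{\rm An $n$-fold correspondence cover of a graph $F$ replaces each vertex by a
block of size $n$ and each edge by a matching between the two blocks. The
correspondence packing number of $F$ is the least $n$ for which every such cover
has a strong colouring, and it is an upper bound for the list packing number
\cite{c1}. A cover has local degree at most $1$ and maximum degree at most
$\Delta(F)$. By Theorem \ref{local}, both packing numbers are at most
$(1+o(1))\Delta(F)$. This confirms asymptotically the conjectures of \cite{c2}.
Complete graphs show that the leading constant is optimal, and so the factor
$1-\eps$ in our theorems cannot be replaced by $1$. The exact conjectures of
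\cite{c2}, and the bound $2\Delta$ for the strong chromatic number of arbitrary
graphs, are not settled here.}
\end{rem}

\end{document}
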